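\documentclass[11pt]{amsart}
\usepackage{fullpage, amsmath, amsthm, amssymb, enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand\interior{\operatorname{int}}
\newcommand\dist{\operatorname{dist}}

\begin{document}

\title{Approximating and interpolating quasiregular mappings in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every quasiregular mapping in $\R^3$ can be approximated on compact sets by piecewise linear quasiregular mappings, whose dilatation is bounded in terms of the dilatation and the largest local index of the original map. No assumption is made on the branch set. We deduce an annulus theorem for non-injective maps: any two $K$-quasiregular mappings given near disjoint compact sets extend to a single $K'$-quasiregular self-map of the $3$-sphere, where $K'$ depends on $K$ alone. The main tool is an extension of the Moise--Bing approximation theorem from homeomorphisms to discrete open maps. We also interpolate, without poles, between an arbitrary quasiregular mapping and a power mapping.
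\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Quasiconformal maps in $\R^3$ can be simplified and joined together with great freedom. Moise \cite{Moise} and Bing \cite{Bing} showed that homeomorphisms between $3$-manifolds can be approximated by piecewise linear (PL) ones. A finiteness argument of Carleson \cite{Carleson}, developed in \cite{Kiikka,TV82,Vai77}, gives approximations of this kind with control of the distortion. Sullivan's deformation and annulus theorems \cite{Sullivan,TV81} then allow one quasiconformal map to be continued into another. These results make no regularity assumption on the given maps.

Much less is available once the maps are allowed to branch. Berstein and Edmonds \cite{BE79} extended PL branched covers from the boundary of a $3$-manifold to its interior, and there are related extension theorems in \cite{HR98,PRW14,PW24}. Drasin and Sastry \cite{DS03} interpolated between explicit maps of power type. Most recently Burkart, Fletcher and Nicks \cite{BFN}, following the planar work \cite{BL23}, joined the quasiregular power maps $p_d$ and $p_{3d}$ across a round ring in $\R^3$ with dilatation independent of $d$. This led them to the first bounded hollow quasi-Fatou components in space. They also drew attention to the scarcity of general interpolation theorems for non-injective maps, and that gap is the subject of this article.

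The results just mentioned start from data that are explicit, or PL in suitable coordinates. The difficulty with a general quasiregular map lies in its branch set, which usually crosses the surface along which we wish to join. The branch set can contain Antoine's necklace \cite{HR98}, and the local index can be arbitrarily large on a Cantor set \cite{Ri85}. For discrete open maps the branch set can be wild even in degree two \cite{MZ54}. There is no known local normal form to take the place of Sto\"ilow's theorem; see \cite{DPT} for a recent survey. We show that approximation and interpolation are possible without one.

\subsection{Statement of results}

Quasiregular maps are assumed to be non-constant on each component of their domain, and $i(x,f)$ denotes the local index. Our first result says that a quasiregular map can be made PL wherever we please.

\begin{theorem}
\label{thm:approx}
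For $K\geq 1$ and $N\in\N$ there exists $K'=K'(K,N)$ with the following property. Let $f:\Omega\to\R^3$ be $K$-quasiregular, let $S\subset\Omega$ be an open set on which $i(x,f)\le N$, and let $\eps:S\to(0,\infty)$ be continuous. Then there is a $K'$-quasiregular map $g:\Omega\to\R^3$ such that
\begin{enumerate}[(a)]
\item $g$ is PL on $S$,
\item $|g(x)-f(x)|<\eps(x)$ for $x\in S$,
\item $g=f$ on $\Omega\setminus S$.
\end{enumerate}
\end{theorem}

The local index is bounded on compact sets, so the theorem applies to every relatively compact $S$. Moreover, the points with $i(x,f)>9K$ form a closed totally disconnected set. Taking $S$ to be its complement gives approximations on all of $\Omega$, PL off that set, with dilatation depending only on $K$. We do not know whether the dependence on $N$ can be removed altogether. It does disappear in our interpolation theorem, where $S^3=\R^3\cup\{\infty\}$.

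\begin{theorem}
\label{thm:annulus}
For $K\geq1$ there exists $K'=K'(K)$ with the following property. If $A\subset S^3$ is compact and $f$ is a $K$-quasiregular map from a neighbourhood of $A$ to $S^3$, then there is a $K'$-quasiregular map $F:S^3\to S^3$ that equals $f$ near $A$.
\end{theorem}

The neighbourhood need not be connected. When $A$ is the boundary of a ring, we obtain an interpolation between any two $K$-quasiregular maps given near its boundary components. The dilatation is independent of their degrees and of the shape of the ring. By the maximum principle, poles cannot be avoided in this generality. They can be avoided when the two maps are close, which gives a non-injective counterpart of Sullivan's deformation theorem.

\begin{theorem}
\label{thm:glue}
For $K\geq1$ there exists $K'=K'(K)$ with the following property. Let $f:\Omega\to\R^3$ be $K$-quasiregular, let $A\subset U\subset\Omega$ with $A$ compact and $U$ open, and let $\eps>0$. Then there exists $\delta>0$ such that, for every $K$-quasiregular $g:U\to\R^3$ with $|g-f|<\delta$, there is a $K'$-quasiregular $F:\Omega\to\R^3$ with $F=g$ near $A$, $F=f$ outside $U$, and $|F-f|<\eps$.
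\end{theorem}

All three theorems rest on a relative version, Proposition~\ref{prop:flex}, of the following topological statement, which also appears to be new.

\begin{theorem}
\label{thm:top}
Every continuous, discrete, open and sense-preserving map between oriented PL $3$-manifolds without boundary is a limit, in the strong $C^0$ topology, of discrete open PL maps.
\end{theorem}

We prove this in section~\ref{sec:top} by induction on the local index. Index one is classical. For index two we combine Pardon's smoothing theorem \cite{Pardon} with the equivariant sphere theorem. For higher index we rebuild the map one cell at a time, in the spirit of Edmonds \cite{Edmonds}, using the theorem of Berstein and Edmonds. In section~\ref{sec:dil} we control the dilatation by Carleson's method, as organized by Tukia and V\"ais\"al\"a \cite{TV82}. Section~\ref{sec:interp} contains the proof of Theorem~\ref{thm:annulus}. There we also join an arbitrary quasiregular map to a power map without poles, so that it can be built into the dynamical examples of \cite{BFN}.

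\section{Preliminaries}

\subsection{Branched covers}\label{sec:bc}

By a \emph{branched cover} we mean a continuous, discrete, open and sense-preserving map between oriented manifolds of the same dimension. Triangulations are locally finite. We call a PL map \emph{positive} if it is an orientation-preserving embedding on each top-dimensional simplex. On a manifold without boundary, the positive maps are exactly the PL branched covers.

The following facts can be found in \cite[I.4]{Rickman}. If $f$ is a branched cover in $\R^3$, then each point $x$ has arbitrarily small \emph{normal neighbourhoods} $X$. These are domains for which $f:X\to Y$ is a proper map of degree $d=i(x,f)$ onto an open ball. The local indices in each fibre add up to $d$. Hence
\begin{equation}\label{eq:E}
E=\{x'\in X: i(x',f)=d\}
\end{equation}
is closed in $X$, and each point of $E$ is the only point of its fibre. If $V\subset Y$ is a domain, then each component of $f^{-1}(V)\subset X$ maps onto $V$, and so
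\begin{equation}\label{eq:conn}
f^{-1}(V)\text{ is connected whenever $V$ meets $f(E)$.}
\end{equation}
If $d\geq2$, then $f(E)$ has topological dimension at most one \cite{CH60,Vai66}. It is therefore nowhere dense and separates no domain.

We often use the stability of the topological degree under uniformly small perturbations. For example, $x$ has a neighbourhood on which all branched covers sufficiently close to $f$ are at most $i(x,f)$-to-one.

\subsection{Quasiregular maps}

Our reference for quasiregular maps is \cite{Rickman}. By Reshetnyak's theorem they are branched covers.

\begin{lemma}
\label{lem:martio}
Let $f:U\to S^3$ be $K$-quasiregular and let $A\subset U$ be compact. There is an open set $G\supset A$, with compact closure in $U$, such that $f(x)\ne\infty$ and $i(x,f)\le 9K$ near $\partial G$.
\end{lemma}

\begin{proof}
The set $H$ of poles and of points with $i(x,f)>9K$ is closed in $U$. By a theorem of Martio \cite[6.8]{Martio}, every non-degenerate continuum contains a point of index at most $9K$. As poles are isolated, $H$ contains no such continuum and so is zero-dimensional. Thus $H\cap A$ lies in a compact, relatively open subset $H_0$ of $H$. Take $G$ to be a small neighbourhood of $A\cup H_0$.
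\end{proof}

Let $I=[-\frac12,\frac12]^3$. For any cube $Q$, we write $\lambda Q$ for the concentric cube that is $\lambda$ times as large. Denote by $\F=\F(K,N)$ the family of $K$-quasiregular maps $u:\interior (16I)\to\R^3$ that are at most $N$-to-one and satisfy
\[ u(0)=0,\qquad 1\le \max_I|u|\le 2. \]

\begin{lemma}
\label{lem:compact}
The family $\F$ is compact under locally uniform convergence.
\end{lemma}

\begin{proof}
Suppose that $u\in\F$ and $|u(x)|=T>2$. By the maximum principle, the component of $\{|u|\geq T\}$ containing $x$ reaches $\partial(16I)$. The curves joining it to $I$ have modulus at least some $c>0$ that depends only on $\dist(x,\partial(16I))$. The $K_O$-inequality \cite[II.2.4]{Rickman} gives $c\le 4\pi KN(\log (T/2))^{-2}$. Hence $\F$ is locally bounded, and so normal. A limit is non-constant and $K$-quasiregular, and it is at most $N$-to-one by stability of the degree.
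\end{proof}

\subsection{Three-manifolds}

Besides standard PL topology, we use the following theorems.

\begin{enumerate}[(T1)]
\item A homeomorphism between PL $3$-manifolds that is PL near a closed set can be approximated, in the strong topology, by PL homeomorphisms that agree with it near that set \cite{Bing,Hamilton,Moise}.

\item Let $A\subset U\subset X$, with $A$ compact and $U$ open in the manifold $X$. Every embedding $U\to X$ sufficiently close to the inclusion agrees on $A$ with a homeomorphism of $X$ that is as close to the identity as we wish \cite[Theorem 5.1]{EK71}.

\item Let $W$ be a compact connected oriented PL $3$-manifold and let $C$ be a PL $3$-ball. Every positive map $\partial W\to\partial C$ of degree at least three extends to a PL branched cover $W\to C$ \cite[\S6]{BE79}.

\item The fixed set of a non-trivial orientation-preserving involution of a connected $3$-manifold without boundary is a $1$-manifold, by Smith theory \cite[Chapter V]{Borel}. Every continuous involution of a smooth $3$-manifold is a limit of smooth involutions in the strong topology \cite{Pardon}.

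\item Let $\tau$ be a smooth or PL orientation-preserving involution of a compact $3$-manifold $M\subset\R^3$. Then $\pi_2$ of each component is generated, as a $\pi_1$-module, by embedded spheres $\Sigma$ with $\tau\Sigma=\Sigma$ or $\tau\Sigma\cap\Sigma=\emptyset$ \cite{Dunwoody,KT80,MY80}. If $M$ is a ball, then so is $M/\tau$ \cite{Waldhausen}.

\item For each open cover $\alpha$ of a $3$-manifold $Y$ without boundary there is an open cover $\beta$ such that every $\beta$-equivalence $\psi:Y'\to Y$, from a $3$-manifold without boundary, is $\alpha$-close to a homeomorphism.
\end{enumerate}

In (T6), a proper map $\psi$ is a \emph{$\beta$-equivalence} if there are a map $s:Y\to Y'$ and homotopies $\psi s\simeq\mathrm{id}$ and $s\psi\simeq\mathrm{id}$ each of whose tracks, viewed in $Y$, lies in a member of $\beta$. This version of the Chapman--Ferry theorem is due to Jakobsche \cite{Jakobsche}, whose hypothesis on fake cells holds by Perelman's theorem \cite{MT07}.

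Statement (T3) is usually given for connected $\partial W$ and simple branching, and we recall the reduction to that case. Extend the map as a product between collars, splitting the branch values into simple ones along the way. Take a small half-disc in the collar of $\partial C$ with its diameter on the inner sphere. Slit open two of its lifts that lie in different components and glue them crosswise. This attaches a $1$-handle to the collar of $\partial W$, which we embed in $W$. Repeating the operation leaves a connected manifold with connected boundary to be filled, and does not change the degree.

\section{Piecewise linear approximation of branched covers}\label{sec:top}

Let $f$ be a branched cover between oriented PL $3$-manifolds without boundary, and write $|y-y'|$ for a metric on the target. We call a compact set $B$ \emph{flexible} if the following holds. For every compact set $A$, every open set $U\supset A$ and every $\eps>0$, there exists $\delta>0$ such that each positive map $g$ on $U$ with $|g-f|<\delta$ agrees near $A$ with a positive map $g'$, defined near $A\cup B$, with $|g'-f|<\eps$. We allow $A=U=\emptyset$.

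\begin{proposition}
\label{prop:flex}
Every compact set is flexible.
\end{proposition}

It is enough to verify the definition when $A\subset B$. Indeed, a map given near $B$ that agrees with $g$ near $A\cap B$ combines with $g$ to give a map near $A\cup B$.

\subsection{Localization and index one}

\begin{lemma}
\label{lem:local}
If every point of a compact set $B$ has a flexible neighbourhood, then $B$ is flexible.
\end{lemma}

\begin{proof}
By compactness and induction, we may assume that $B\subset\interior B_1\cup\interior B_2$ with $B_1,B_2$ flexible. Let $A'\subset U$ be a compact neighbourhood of $A$. Apply the flexibility of $B_2$ to the compact set $A\cup(B\setminus\interior B_2)$, its neighbourhood $\interior A'\cup\interior B_1$, and $\eps$, to obtain $\delta_2$. Then apply the flexibility of $B_1$ to $A'$, $U$ and $\delta_2$ to obtain $\delta$.
\end{proof}

We may therefore work in charts. In the next four lemmas, $f:X\to Y$ is the restriction of a branched cover to a normal neighbourhood in $\R^3$, its degree is $d$, and $E$ is given by \eqref{eq:E}. Further, $B\subset X$ is a closed round ball, $A\subset B$ and $U\subset X$.

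\begin{lemma}
\label{lem:one}
If $d=1$, then $B$ is flexible.
\end{lemma}

\begin{proof}
Choose a compact neighbourhood $A'$ of $A$ and an open set $U'\supset A'$ with compact closure in $U$. If $\delta$ is small, then $g$ is injective on $U'$: two points with the same image are close because $f$ is injective, and then equal by stability of the degree. By (T2), $f^{-1}\circ g$ agrees on $A'$ with a homeomorphism $h$ of $X$ close to the identity. Now $f\circ h$ equals $g$ on $A'$, and we apply (T1).
\end{proof}

\subsection{Index two}

Suppose that $d=2$. Exchanging the points of each fibre defines an orientation-preserving involution $\iota$ of $X$ with fixed set $E$. By (T4), $E$ is a $1$-manifold, possibly wild. The next lemma finds invariant spheres at a definite scale for every involution near $\iota$, even one that is only defined on a shell.

\begin{lemma}
\label{lem:sphere}
Let $p\in E$ and $\overline{B(p,R)}\subset X$. There exist $r,\gamma>0$ with the following property. Let $\tau$ be a smooth or PL orientation-preserving involution of an open set containing the shell $T=\{r\le|x-p|\le R\}$, with $|\tau-\iota|<\gamma$ on $T$. Then $\interior T$ contains a sphere $\Sigma$, smooth or PL respectively, that encloses $p$ and is mapped to itself by $\tau$ preserving orientation.
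\end{lemma}

\begin{proof}
Take a small round sphere $\Sigma_0$ centered at $p$, and then $r$, so that $\Sigma_0\cup\iota\Sigma_0\subset\interior T$. Choose $\gamma<\dist(p,\iota T)$ so small that $\tau\Sigma_0\subset\interior T$. Let $M\subset\interior T$ be a compact invariant submanifold that is a neighbourhood of $\Sigma_0\cup\tau\Sigma_0$. Since $\Sigma_0$ has winding number one about $p$, one of the spheres $\Sigma$ in (T5) encloses $p$.

Orient $\Sigma$ outwards. As $\iota$ fixes $p$ and preserves orientation, $\iota|_\Sigma$ has winding number one about $p$. By the choice of $\gamma$, so does $\tau|_\Sigma$. If $\Sigma$ and $\tau\Sigma$ were disjoint, then they would bound a region in $T$. The involution would preserve this region and its orientation while exchanging its boundary components, and the winding number would be $-1$. Hence $\tau\Sigma=\Sigma$, with the orientation preserved.
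\end{proof}

\begin{lemma}
\label{lem:absolute}
If $d=2$, then $f$ is a uniform limit of positive maps $X\to Y$.
\end{lemma}

\begin{proof}
By (T4), take a smooth involution $\tau$ of $X$ close to $\iota$ in the strong topology. It preserves orientation, so $Y'=X/\tau$ is a $3$-manifold without boundary. Let $q:X\to Y'$ be the quotient map. As $Y$ is convex, we may define
\[ \psi:Y'\to Y,\qquad \psi(q(x))=\tfrac12\big(f(x)+f(\tau x)\big). \]
Then $\psi\circ q$ is close to $f$ in the strong topology, and in particular $\psi$ is proper.

We claim that each neighbourhood $V$ of a point $y\in Y$ contains a neighbourhood $V'$ of $y$ such that, for all $\tau$ sufficiently close to $\iota$,
\begin{equation}\label{eq:cell}
\emptyset\neq\psi^{-1}(V')\subset \Delta\subset\psi^{-1}(V)\quad\text{for some $3$-cell }\Delta.
\end{equation}
If $y\notin f(E)$, take a small closed ball $D$ about one preimage of $y$, disjoint from $\iota D$. Let $\Delta=q(D)$ and choose $V'$ with $\overline{V'}\subset f(\interior D)$. If $y=f(p)$ with $p\in E$, choose $R$ with $f(\overline{B(p,R)})\subset V$. The sphere from Lemma~\ref{lem:sphere} bounds an invariant ball $D\supset B(p,r)$, and $\Delta=q(D)$ is a $3$-cell by (T5). Choose $V'$ with $f^{-1}(\overline{V'})\subset B(p,r)$. This proves the claim.

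By paracompactness, each open cover of $Y$ has a locally finite refinement such that, for all $\tau$ in a strong neighbourhood of $\iota$, each member $V'$ of the refinement satisfies \eqref{eq:cell} with a member $V$ of the cover. Starting from a cover $\beta$, alternate such refinements with star-refinements a fixed finite number of times, and only then choose $\tau$. The usual extension over skeleta, as in \cite{Lacher}, shows that $\psi$ is a $\beta$-equivalence. Namely, send each vertex of a fine triangulation of $Y$ to a point whose $\psi$-image is nearby, and extend over edges, faces and $3$-simplices inside the cells \eqref{eq:cell} to obtain $s$. Construct $s\psi\simeq\mathrm{id}$ in the same way over the cells $\sigma\times[0,1]$, where $\sigma$ runs through a fine triangulation of $Y'$. For $\psi s\simeq \mathrm{id}$ use line segments.

By (T6), $\psi$ is close to a homeomorphism $h:Y'\to Y$. There are triangulations of $X$ and $Y'$ that make $q$ simplicial \cite{Illman}. Apply (T1) to $h$, and to the identity from the standard PL structure on $X$ to the new one. Composing the resulting maps with $q$ gives a discrete open PL map close to $f$. It is positive by stability of the degree.
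\end{proof}

\begin{lemma}
\label{lem:two}
If $d=2$, then $B$ is flexible.
\end{lemma}

\begin{proof}
We use $g$ along one part of $E$ and Lemma~\ref{lem:absolute} along the rest, leaving finitely many holes to be filled by coning.

As $E$ is a $1$-manifold, $A\cap E$ has a compact neighbourhood $J$ in $E\cap U$ whose frontier in $E$ is a finite set $\{p_1,\dots,p_m\}$. Write $y_j=f(p_j)$. Choose $t<\eps/4$ so that the sets $X_j=f^{-1}(\overline{B(y_j,2t)})$ are compact, pairwise disjoint and disjoint from $A$. Choose $R_j$ with $f(\overline{B(p_j,R_j)})\subset B(y_j,t)$, and let $r_j$ and the shell $T_j$ be as in Lemma~\ref{lem:sphere}. Finally choose $s>0$ with $f^{-1}(\overline{B(y_j,s)})\subset B(p_j,r_j)$ for all $j$, and set
\[ O=\bigcup_j f^{-1}(B(y_j,s/2)),\qquad B'=\Big(B\cup\bigcup_jX_j\Big)\setminus O. \]

The compact sets $A\cup(J\setminus O)$ and $(E\cap B')\setminus J$ are disjoint. Fix disjoint neighbourhoods of them, the first inside $U$. Use $g$ on the first and a map from Lemma~\ref{lem:absolute} on the second. Outside slightly smaller neighbourhoods, what remains of $B'$ is a compact subset of $X\setminus E$, which is flexible by Lemmas~\ref{lem:local} and~\ref{lem:one}. So, given $\delta'>0$, if $\delta$ is small then $g$ agrees near $A$ with a positive map $g_1$, defined near $B'$, with $|g_1-f|<\delta'$.

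Fix $j$. For small $\delta'$, the set
\[ G_j=\{x\in X_j\setminus O: s<|g_1(x)-y_j|<t\} \]
is open and contains $T_j$, and $g_1$ maps it properly with degree two onto an open shell. Let $\tau$ be the covering involution. Then $\tau\to\iota$ uniformly as $\delta'\to0$. Otherwise we could find points $x_k\to x$ with $\tau_kx_k\to x'\ne\iota x$. Since $f(x')=f(x)$, this gives $x'=x\neq\iota x$. But then the fibre $\{x_k,\tau_kx_k\}$ would also contain a point near $\iota x$, by stability of the degree, which is impossible.

Thus Lemma~\ref{lem:sphere} applies. It gives a PL sphere $\Sigma\subset T_j$ on which $\tau$ is a non-trivial orientation-preserving involution. So $g_1|_\Sigma$ is a double branched cover onto an embedded PL sphere $\Sigma'\subset B(y_j,t)$. It respects the outward orientations, because it has winding number two about $y_j$, as $f|_\Sigma$ does. Both spheres bound PL balls. We redefine $g_1$ inside $\Sigma$ as the cone on $g_1|_\Sigma$, with respect to cone structures on these balls. This map is positive and differs from $f$ by at most $2t$. As the balls cover $O$ and miss $A$, doing this for every $j$ gives $g'$.
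\end{proof}

\subsection{Index at least three}

\begin{lemma}
\label{lem:three}
If $d\geq3$ and every compact subset of $X\setminus E$ is flexible, then $B$ is flexible.
\end{lemma}

\begin{proof}
Choose closed balls $L_0,L_1\subset Y$ with $f(B)\subset\interior L_0$ and $L_0\subset\interior L_1$. We may assume that $\eps<\dist(f(B),\partial L_0)$. Let $A'\subset U$ be a compact neighbourhood of $A$ and put
\[ Z=L_1\cap f(E\setminus\interior A'). \]
Each $z\in Z$ has just one preimage, and it is not in $A$. By compactness there exists $\theta\in(0,\eps/8)$ such that, for each $z\in Z$, there is a closed round ball $O_z$ with
\begin{equation}\label{eq:Oz}
f^{-1}\big(\overline{B(z,3\theta)}\big)\subset O_z\subset X\setminus A\quad\text{and}\quad |f-z|<\eps/2\text{ on }O_z.
\end{equation}

\emph{Step 1: a cell structure in the target.}
Tile $\R^3$ by congruent cubes of diameter less than $\theta$, and let $P$ be the union of those that meet $L_0$. We take them so small that $P\subset\interior L_1$ and that $f(\interior B)$ contains a vertex. After a generic translation, no vertex lies in $Z$, and every cube that meets $Z$ contains a point of $Z$ in its interior. Indeed, for each vertex or cube the exceptional translations are nowhere dense.

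Call a closed cell of $P$ \emph{bad} if it meets $Z$, and \emph{good} otherwise. Let $P^1$ be the $1$-skeleton and $P_0$ the union of the good cells. For each bad cube $C$, with center $y_C$, we use \eqref{eq:conn} to fix a continuum $\Gamma_C\subset f^{-1}(\interior C)$ that contains $f^{-1}(y_C)$ in its interior.

\emph{Step 2: a covering over the $1$-skeleton.}
For each bad edge $e$ choose a thin box $D_e\subset\interior L_1$, of diameter less than $\theta$, whose axis is a segment of $e$ and whose interior contains $e\cap Z$. We may take these boxes disjoint from each other, from $P_0$ and from the sets $f(\Gamma_C)$. Since $Z$ separates no domain, there is a PL arc $e'$ spanning $D_e$ that avoids $Z$ and coincides with the axis near its ends.

The arc $e'$ may be knotted. Nevertheless there is a PL map $\pi:D_e\to D_e$, equal to the identity on $\partial D_e$, that takes a tube around $e'$ homeomorphically onto a tube around the axis and takes the complement of the first tube into that of the second. To see this, match the tubes so that preferred longitudes correspond. The resulting map on the boundary of the knot exterior extends over the exterior, because the target solid torus is a $K(\Z,1)$. Extend $\pi$ by the identity outside the boxes.

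The set $\pi^{-1}(P_0\cup P^1)$ has a compact neighbourhood $\Lambda\subset L_1\setminus Z$, and $f^{-1}(\Lambda)\setminus\interior A'$ is a compact subset of $X\setminus E$. So, given $\delta'>0$, if $\delta$ is small then $g$ agrees near $A'$ with a map $g_1$ that is positive near $f^{-1}(\Lambda)$ and satisfies $|g_1-f|<\delta'$. Extend $g_1$ to a PL map on $X$ satisfying the same inequality, and let $\phi=\pi\circ g_1$. For small $\delta'$ we have the following.
\begin{enumerate}[(i)]
\item $\phi=g$ near $A$, $|\phi-f|<2\theta$, and $\phi(\interior B)$ contains a neighbourhood of a vertex of $P$.
\item $\phi$ is proper of degree $d$ over a neighbourhood of $P$, and positive over a neighbourhood of $P_0\cup P^1$.
\item If $C$ is a cube and $z\in C\cap Z$, then $\phi^{-1}(y_C)\subset\Gamma_C\subset\phi^{-1}(\interior C)$ and $\phi^{-1}(C)\subset\interior O_z$.
\end{enumerate}
Translate the tiling very slightly into general position with respect to $\phi$, keeping the labels good and bad and the points $y_C$ and $z$. These properties persist. Now $\phi$ is a $d$-sheeted covering near $P^1$, the preimage of each face is a compact surface, and the preimage of each cube is a compact $3$-manifold.

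\emph{Step 3: a decomposition of the domain.}
Let $C$ be a bad cube, and let $M_C$ be the component of $\phi^{-1}(C)$ containing $\Gamma_C$. Any other component misses $\phi^{-1}(y_C)$ and so has degree zero. By (ii), it contains no point over $P^1$. Hence $M_C$ contains $\phi^{-1}(C\cap P^1)$, and with it every component of $\phi^{-1}(\sigma)$ that has non-empty boundary, for each face $\sigma$ of $C$. Denote the union of these components by $S_\sigma$.

A closed component $\Sigma$ of $\phi^{-1}(\sigma)$ can occur only if $\sigma$ is bad. It lies in a ball $O_z$, and so bounds a compact region in $O_z$. This region misses $\phi^{-1}(P^1)$. Indeed, each component of $\phi^{-1}(P^1)$ is disjoint from $\Sigma$ and maps onto $P^1$, which has diameter greater than $2\eps$, whereas $|\phi-z|<\eps$ on $O_z$. In particular, every $M_C$, and the preimage of every good cube, lies on the outside of $\Sigma$.

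Let $W_C$ be the union of $M_C$ with the regions bounded by those closed components $\Sigma$ that lie in $\partial M_C$. For good cubes and faces put $W_C=\phi^{-1}(C)$ and $S_\sigma=\phi^{-1}(\sigma)$. The manifolds $W_C$ have disjoint interiors and $\partial W_C=\bigcup_{\sigma\subset C}S_\sigma$. For bad $C$, the manifold $W_C$ is connected and lies in the balls $O_z$ of (iii). The frontier of $W=\bigcup W_C$ lies in $\phi^{-1}(\partial P)$, which misses $B$. Since $B$ is connected and meets $W$ by (i), we have $B\subset\interior W$.

For each bad face $\sigma$, choose a cube $C\subset P$ containing it; this cube is bad. Join the components of $S_\sigma$ by thin tubes in $W_C$, all tubes being pairwise disjoint. Remove these tubes from $W_C$ and add them to $W_{C'}$, where $C'$ is the other cube containing $\sigma$. If $C'\not\subset P$ we discard them, which does not affect $B$, by \eqref{eq:Oz} and the choice of $\eps$. After this change $S_\sigma$ and $W_C$ are connected for all bad $\sigma$ and $C$, and the curves $\partial S_\sigma$ are as before.

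\emph{Step 4: filling in.}
Let $g'=\phi$ over $P_0\cup P^1$. For a bad face $\sigma$, the covering $\partial S_\sigma\to\partial\sigma$ extends to a positive map $S_\sigma\to\sigma$. To construct one, cone off each boundary curve, and glue sheets crosswise along slits until the surface is connected and has the genus of $S_\sigma$. For each bad cube we now have a positive map $\partial W_C\to\partial C$ of degree $d\geq3$, and we extend it over $W_C$ by (T3).

The resulting map $g'$ is positive near $B$. It differs from $\phi$ only in finitely many balls $O_z$, so it equals $g$ near $A$. Where it differs, \eqref{eq:Oz} gives $|g'-f|<\eps/2+3\theta<\eps$. Elsewhere the estimate follows from (i).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flex}]
By Lemma~\ref{lem:local}, it suffices to show that each point $x$ has a flexible neighbourhood. We use induction on $d=i(x,f)$. Lemmas~\ref{lem:one} and~\ref{lem:two} deal with $d\le2$. If $d\geq3$, then the points of $X\setminus E$ have index less than $d$. So the hypothesis of Lemma~\ref{lem:three} holds by induction and Lemma~\ref{lem:local}.
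\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
Cover the domain by compact sets $B_k$ that have a locally finite family of compact neighbourhoods $B_k'$, with $B_k'\cap B_l'=\emptyset$ for $|k-l|\geq2$. Proposition~\ref{prop:flex} with $A=\emptyset$ gives positive approximations on the sets $B'_k$ with $k$ even. Choose them close enough for the proposition to apply to each $B_k$ with $k$ odd, with $A=B_{k-1}\cup B_{k+1}$ and the desired error. This imposes only finitely many conditions on each of them, and the resulting maps fit together.
\end{proof}

\section{Controlling the dilatation}\label{sec:dil}

\subsection{Finitely many local models}

A \emph{grid} on an open set $S\subset\R^3$ is a locally finite tiling of $S$ by closed dyadic cubes $Q$ such that $16Q\subset S$, and such that the side lengths of $Q$ and $Q'$ differ by a factor of at most two whenever $16Q$ meets $16Q'$. If $\rho:S\to(0,1]$ is $\frac1{100}$-Lipschitz and $\rho(x)\le\frac1{100}\dist(x,\partial S)$, then the maximal dyadic cubes $Q$ with side length at most $\min_Q\rho$ form a grid. So there are arbitrarily fine grids.

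Let $c_Q$ be the center of $Q$, and let $\alpha_Q:I\to Q$ be given by scaling and translation. The next result turns a map that is nearly quasiregular on each cube into a PL quasiregular map.

\begin{proposition}
\label{prop:finite}
Given $K$ and $N$, there exist $\eta>0$ and a finite set $\mathcal P$ of positive maps $I\to\R^3$ with the following property. Let $\phi:S\to\R^3$ be continuous. Suppose that for each cube $Q$ of a grid on $S$ there are $a_Q\in 2^{\Z}$ and $u_Q\in\F(K,N)$ with
\begin{equation}\label{eq:near}
\left|\frac{\phi\circ\alpha_Q-\phi(c_Q)}{a_Q}-u_Q\right|\le\eta\quad\text{on }8I.
\end{equation}
Then there is a positive map $g:S\to\R^3$ such that, for each $Q$, we have $|g-\phi|\le a_Q$ on $Q$ and
\begin{equation}\label{eq:model}
g\circ\alpha_Q=a_Qp+b_Q\quad\text{on $I$, for some $p\in\mathcal P$ and $b_Q\in a_Q\Z^3$.}
\end{equation}
\end{proposition}

\begin{proof}
We will take $\eta\le\frac12$. Call $Q$ and $Q'$ neighbours if $2Q$ meets $2Q'$. In this case $Q'\subset8Q$. By \eqref{eq:near} and Lemma~\ref{lem:compact}, the oscillation of $\phi$ on $Q'$ is at least $a_{Q'}/2$ and at most a constant times $a_Q$. So there is a power of two $L=L(K,N)$ with
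\begin{equation}\label{eq:L}
a_{Q'}\le La_Q\quad\text{for neighbours $Q$ and $Q'$.}
\end{equation}
Choose $b_Q\in a_Q\Z^3$ with $|b_Q-\phi(c_Q)|\le a_Q$, and for any map $v$ write $v^Q=(v\circ\alpha_Q-b_Q)/a_Q$. Then $\phi^Q$ is within $\eta$ on $8I$ of the compact family $\F'=\{u+b:u\in\F,\ |b|\le1\}$.

Colour the cubes with $1,\dots,m$, where $m$ is an absolute constant, so that distinct neighbours have different colours. Fix $2>\lambda_0>\dots>\lambda_m>1$. We construct maps $g_j$ on the union of the cubes $\lambda_jQ$, with $Q$ of colour at most $j$, such that for these $Q$
\begin{equation}\label{eq:stage}
|g_j^Q-\phi^Q|<\eps_j\ \text{ on }\lambda_jI,\qquad g_j^Q|_{\lambda_jI}\in\mathcal P_j.
\end{equation}
Here the numbers $\eps_j$ and the finite sets $\mathcal P_j$ of positive maps depend only on $K$ and $N$. For $Q$ of colour $j$ put
\[ A_Q=\alpha_Q^{-1}\Big(\lambda_jQ\cap\bigcup\lambda_jQ'\Big),\qquad U_Q=\alpha_Q^{-1}\Big(\interior (2Q)\cap\bigcup\interior(\lambda_{j-1}Q')\Big), \]
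where the unions are over cubes of smaller colour. Among all grids, only finitely many pairs $(A_Q,U_Q)$ occur.

We first choose the $\eps_j$ by downward induction, starting from $\eps_m=1$. For $u\in\F'$, Proposition~\ref{prop:flex} with $B=\lambda_jI$ and error $\eps_j/2$ gives a number $\delta(u)\le\eps_j/2$ that works for all these pairs. Cover $\F'$ by finitely many balls of radius $\delta(u)/3$ about maps $u$, in the supremum norm on $2I$. Let $\mathcal U_j$ be the set of centers and let $\delta_j$ be the smallest radius. Set $\eps_{j-1}=\delta_j/L$. At the end, set $\eta=\min_j\delta_j$.

We next choose the $\mathcal P_j$ and $g_j$ by upward induction, starting from the empty map $g_0$. Let $Q$ have colour $j$. There exists $u\in\mathcal U_j$ with $|\phi^Q-u|<2\delta(u)/3$ on $2I$. By \eqref{eq:L} and \eqref{eq:stage}, we then have $|g_{j-1}^Q-u|<\delta(u)$ on $U_Q$. So $g_{j-1}^Q|_{A_Q}$ extends to a positive map on $\lambda_jI$ that is within $\eps_j/2$ of $u$, and hence within $\eps_j$ of $\phi^Q$.

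There are only finitely many possibilities for $g_{j-1}^Q|_{U_Q}$. Indeed, this map is determined by the relative positions of the neighbours $Q'$, their models in $\mathcal P_{j-1}$, the ratios $a_{Q'}/a_Q$, and the vectors $(b_{Q'}-b_Q)/a_Q$, which lie in a bounded part of $L^{-1}\Z^3$. We may therefore fix in advance one extension for each possible quadruple $(A_Q,U_Q,g_{j-1}^Q|_{U_Q},u)$. Let $\mathcal P_j$ consist of these extensions and the restrictions to $\lambda_jI$ of members of $\mathcal P_{j-1}$. The cubes $2Q$ of colour $j$ are disjoint, so the extensions combine with $g_{j-1}$ to define $g_j$.

Finally, take $g=g_m$ and let $\mathcal P$ consist of the restrictions to $I$ of members of $\mathcal P_m$.
\end{proof}

\subsection{Approximation and gluing}

Suppose that $f$ is $K$-quasiregular and at most $N$-to-one on $16Q$. Define $a_Q(f)\in2^{\Z}$ by
\[ a_Q(f)\le\max_Q|f-f(c_Q)|<2a_Q(f). \]
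With $\phi=f$ and $a_Q=a_Q(f)$, the quotient in \eqref{eq:near} itself belongs to $\F$.

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Choose a grid on $S$ so fine that $f$ is at most $N$-to-one on each $16Q$ and $a_Q(f)<\min_Q\eps$. Let $g$ be given on $S$ by Proposition~\ref{prop:finite} with $\phi=f$, and let $g=f$ elsewhere. Then (a)--(c) hold. By \eqref{eq:model}, the dilatation of $g$ on $S$ is at most the largest dilatation in $\mathcal P$.

It remains to consider $\Omega\cap\partial S$. As cubes approach a point of this set their size tends to zero, and so does $a_Q(f)$. Hence $g$ is continuous. By Lemma~\ref{lem:compact}, $\int_I|Du|^3$ has a positive lower bound on $\F$. Together with \eqref{eq:model}, this gives
\[ \int_Q|Dg|^3\le C a_Q^3\le C'\int_Q|Df|^3. \]
So $D(g-f)$ is locally in $L^3$ up to $\Omega\cap\partial S$. For each coordinate $w$ of $g-f$ and each $t>0$, the truncations $(\pm w-t)^+$ vanish near $\Omega\setminus S$. Letting $t\to0$ shows that $g-f\in W^{1,3}_{\mathrm{loc}}(\Omega)$, with derivative zero almost everywhere outside $S$. Thus $g$ is $K'$-quasiregular.
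\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:glue}]
Let $N=\lfloor9K\rfloor$ and take $G$ from Lemma~\ref{lem:martio}. Let $S$ be a neighbourhood of $\partial G$, with compact closure in $U\setminus A$, such that $i(x,f)\le N$ on $\overline S$. Fix a grid on $S$ so fine that $f$ oscillates by less than $\eps/2$ on each cube, and that all quasiregular maps sufficiently close to $f$ are at most $N$-to-one on each $16Q$.

Let $\chi:\Omega\to[0,1]$ be continuous and equal to the indicator function of $G$ outside a compact subset of $S$. Put $\phi=\chi g+(1-\chi)f$. Apart from a finite set of cubes that does not depend on $g$, the map $\phi$ coincides on $16Q$ with $f$ or with $g$, and we take $a_Q=a_Q(\phi)$. For the remaining cubes we take $a_Q=a_Q(f)$, and \eqref{eq:near} holds once $\delta$ is small. Let $F$ be given on $S$ by Proposition~\ref{prop:finite}, and let $F=\phi$ elsewhere. As in the previous proof, $F$ is $K'$-quasiregular. Moreover $|F-f|<\eps/2+3\delta$, which is less than $\eps$ for small $\delta$.
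\end{proof}

\section{Interpolating between quasiregular maps}\label{sec:interp}

\subsection{The annulus theorem}

To extend a PL map we use a device that goes back to Alexander \cite{Alexander}. We extend linearly in any non-degenerate way, and send each wrongly oriented simplex to the complement of its image. The work lies in using only finitely many shapes of simplex.

\begin{proof}[Proof of Theorem~\ref{thm:annulus}]
After a M\"obius map we may assume that $\infty\in A$. Let $N=\lfloor9K\rfloor$ and take $G$ from Lemma~\ref{lem:martio}; we may assume that $G\ne S^3$. Choose bounded neighbourhoods $S',S$ of $\partial G$ with $\overline{S'}\subset S$ and $\overline S\cap A=\emptyset$, such that $f$ is defined and finite, with index at most $N$, on $\overline S$. After scaling, $|f|\le\frac12$ on $S$.

Let $h\in2^{\Z}$ be small, and use the grid on $S$ given by $\rho=\min\{h,\frac1{100}\dist(\cdot,\partial S)\}$. It contains all dyadic cubes of side $h$ that meet $S'$. Let $g$ be the modification of $f$ from the proof of Theorem~\ref{thm:approx} for this grid, and write $a_Q=a_Q(f)$. Let $D$ be the union of the dyadic cubes of side $h$ that meet $\R^3\setminus G$. This is a compact set disjoint from $A$, and $\partial D$ lies within $2h$ of $\partial G$. We set $F=g$ outside $\interior D$, and it remains to define $F$ in $D$. From now on all cubes have side $h$.

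\emph{Step 1: choosing scales.}
Lemma~\ref{lem:compact} shows that doubling a small cube centered in $\overline S$ multiplies the oscillation of $f$ by at most a constant. Hence there are $c,\kappa>0$, independent of $h$, with
\begin{equation}\label{eq:lower}
ch^\kappa\le a_Q\le1\quad\text{for }Q\subset S'.
\end{equation}
Let $\mathcal B$ be the set of cubes in $D$ that meet $\partial D$. Let $n(Q,Q')$ be the least number of steps in a chain of touching cubes from $Q$ to $Q'$. With $L$ as in \eqref{eq:L}, define for $Q\subset D$
\[ \hat a_Q=\min\Big\{1,\ \min_{Q'\in\mathcal B}L^{n(Q,Q')}a_{Q'}\Big\}. \]
These are powers of two, and they differ by a factor of at most $L$ on touching cubes. If $L^{n(Q,Q')}a_{Q'}<L$, then \eqref{eq:lower} shows that the chain has length $O(h\log(1/h))$. It therefore lies in $S'$ when $h$ is small. By \eqref{eq:L}, it follows that $a_Q\le\hat a_Q$ for $Q\subset S'\cap D$, with equality for $Q\in\mathcal B$. It also follows that $\hat a_Q=1$ if $Q$ touches a cube not contained in $S'$.

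Let $y_Q=f(c_Q)$ if $Q\subset S'$, and $y_Q=0$ otherwise. We conclude that
\begin{equation}\label{eq:y}
|y_Q-y_{Q'}|\le C\hat a_Q\quad\text{for touching cubes in $D$,}
\end{equation}
where $C$ depends only on $K$.

\emph{Step 2: a non-degenerate extension.}
Fix a triangulation of $I$ that is symmetric in the three coordinate planes and on whose simplices every member of $\mathcal P$ is affine. Its copies triangulate $D$. Put $\phi=g$ at the vertices in $\partial D$. For each simplex, the images of such vertices are affinely independent, since $g$ is affine and non-degenerate on the simplices of the cubes in $\mathcal B$.

Treat the other vertices one at a time. For a vertex $v$, choose a cube $Q$ containing it. Each simplex containing $v$ forbids the affine hull of the images of its vertices treated so far, which lies in a plane. The number of these planes is bounded in terms of $K$. So we can choose $\phi(v)\in\hat a_Q\Z^3$ outside all of them with $|\phi(v)-y_Q|\le C_1\hat a_Q$, where $C_1=C_1(K)$. Extend $\phi$ affinely over each simplex. Then $\phi=g$ on $\partial D$, and $\phi$ is non-degenerate on every simplex.

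By \eqref{eq:model} and \eqref{eq:y}, the vertices of a simplex in $Q$ are mapped to points of a lattice of mesh $\hat a_Q/L$, or of one of boundedly many translates of it determined by $\mathcal P$. These points lie within a bounded multiple of $\hat a_Q$ of $y_Q$. Hence, up to scaling and translation in the domain and range, the restrictions of $\phi$ to $3$-simplices belong to a finite list that depends only on $K$.

\emph{Step 3: correcting the orientation.}
Let $\sigma$ be a $3$-simplex of $D$. If $\phi|_\sigma$ preserves orientation, put $F=\phi$ on $\sigma$. Otherwise let $b$ be the barycenter of $\phi(\sigma)$, and put $F=j_\sigma\circ\phi$ on $\sigma$, where
\[ j_\sigma(b+tw)=b+w/t\qquad\text{for }b+w\in\partial\phi(\sigma),\ 0\le t\le1. \]
The map $j_\sigma$ fixes $\partial\phi(\sigma)$ pointwise, reverses orientation and is bi-Lipschitz in the spherical metric. Its dilatation depends only on the shape of $\phi(\sigma)$. Thus $F$ is continuous, is Lipschitz in the spherical metric near $D$, and has dilatation bounded in terms of $K$.
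\end{proof}

\subsection{Interpolating to a power map}

For odd $d$, let $p_d$ be the power map used in \cite{BFN}. It is defined by $p_d(\mathcal Z(x))=\mathcal Z(dx)$, where $\mathcal Z$ is a Zorich map. It has degree $d^2$ and satisfies $|p_d(x)|=|x|^d$. Since $\mathcal Z$ identifies a square pillow with the unit sphere, $p_d$ is bi-Lipschitz conjugate on that sphere to a PL branched cover. In the next result there are no poles, but we claim no uniform bound on the dilatation.

\begin{theorem}
\label{thm:power}
Let $f$ be a quasiregular map from a neighbourhood of $\overline{B(0,1)}$ to $\R^3$, and let $d$ be a sufficiently large odd integer. If $R>1$ and $cR^d>\max_{|x|=1}|f(x)|$, then there is a quasiregular map $F:\R^3\to\R^3$ that equals $f$ for $|x|\le1$ and equals $c\cdot p_d$ for $|x|\geq R$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:approx}, we may assume that $f$ is PL near the boundary of a convex polyhedron $P$ slightly larger than the unit ball. Extend $f$ over a triangulation of $S^3\setminus\interior P$ by choosing generic values in $\R^3$ at the interior vertices. Map each wrongly oriented simplex to the complement of its image by a PL homeomorphism. If $C$ is a large cube, then the preimage of its exterior consists of $k$ balls outside $P$, each mapped homeomorphically. Removing them leaves a branched cover $F:W\to C$ of degree $k$, where $W$ is $S^3$ with $k$ holes.

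Given a PL disc $\beta\subset W\setminus P$ near which $F$ is injective, we may add a sheet: slit $W$ along $\beta$, slit a new copy of $C$ along $F(\beta)$, and glue crosswise. If $\beta\subset\interior W$, this creates one more hole. So we may assume that $k=(d^2+1)/2$.

Now let $\beta$ be a thin band along a generic arc joining two components of $\partial W$. Slitting $W$ along $\beta$ removes a tube. The slit copy of $C$ is a knot exterior, attached to the wall of this tube along a meridional annulus. The new manifold is therefore $W$ with a thinner, possibly knotted, tube removed, and two holes have merged into one. After $k-1$ such steps $W$ is a ball, and $F:\partial W\to\partial C$ has degree $2k-1=d^2$.

Any two PL branched covers $S^2\to S^2$ of the same degree are the ends of a PL branched cover of $S^2\times[0,1]$ by itself. This follows by making both simple and using the classical uniqueness of simple covers; see \cite{BE79}. After adding collars, we may thus assume that $F|_{\partial W}$ is carried to $c\cdot p_d|_{\partial B(0,R)}$ by orientation-preserving bi-Lipschitz homeomorphisms of the boundary spheres. By the Lipschitz annulus theorem \cite{Sullivan,TV81}, these extend to bi-Lipschitz maps $W\to\overline{B(0,R)}$ and $C\to\overline{B(0,cR^d)}$ that are the identity on $\overline{B(0,1)}$ and on a ball containing its $f$-image, respectively. This gives the required map.
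\end{proof}

\begin{rem}
The transcendental type map of \cite[Theorem 1]{BFN} equals a multiple of $p_{3^k}$ on suitable rings, with $k\to\infty$. By Theorem~\ref{thm:power}, it can be changed inside one of these rings so as to equal any given quasiregular map $f$ on $\overline{B(0,1)}$. The arguments of \cite[section 4]{BFN} concerning the later rings only involve orbits that stay outside the altered region. So every such $f$ extends from the closed unit ball to a quasiregular map of transcendental type that has bounded hollow quasi-Fatou components and round spheres as Julia components.
\end{rem}

\end{document}
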